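\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Solvability at radial points]{The Nirenberg--Treves condition at radial points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We study solvability at radial points, the simple characteristic points
which the Nirenberg--Treves conjecture leaves out. For smooth complex
principal symbols, we prove that condition $(\Psi)$ is equivalent to
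microlocal solvability on every Lagrangian submanifold of radial points,
and at generic radial points. For analytic symbols, condition $(P)$
suffices at every nonresonant radial point. The criterion fails in
general: we give a second order operator with polynomial coefficients and
simple characteristics which satisfies $(P)$ and is not locally solvable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the solvability of a pseudodifferential operator $P$
with complex principal symbol $p$ at a radial point, that is, at a zero of
$p$ where the Hamilton vector field is a nonzero multiple of
$\xi\cdot\partial_\xi$. At every other zero with $dp\neq0$, solvability is
equivalent to condition $(\Psi)$, by Dencker's resolution \cite{dencker} of
the Nirenberg--Treves conjecture. We prove the same equivalence on any
Lagrangian submanifold of radial points and at generic radial points. We
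also show that it cannot be extended to all radial points. On
$\R^4_y\times\R_z$, with $D_j=\frac1i\partial_{y_j}$, put
\[
a=y_1^2(y_3^2-y_4^2)^2,\qquad \beta=y_2(y_1^2+y_2^2),\qquad
V=\tfrac12(\beta D_1+D_1\beta),
\]
and, for $c\in\R$,
\begin{equation}\label{example}
P_c=D_zzD_z+|D_y|^2+(c\,y_3y_4-V-iD_3\,a)D_z,
\end{equation}
where all products are compositions of operators. The principal symbol is
independent of $c$, has nowhere vanishing differential, and satisfies the
Nirenberg--Treves condition. Nevertheless $P_c$ is locally solvable at the
origin if and only if $c=0$.

For real principal symbols, radial points have been studied since the work
of Guillemin and Schaeffer \cite{gs}. They are central to the scattering
theory of Melrose \cite{melrose} and of Hassell, Melrose, and Vasy
\cite{hmv}, and to the Fredholm theory of Vasy \cite{vasy}. Around a
Lagrangian submanifold of radial points, Haber and Vasy \cite{hv} described
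the propagation of singularities, Haber \cite{haber} found a normal form,
and Galkowski and Zworski \cite{gz} proved analytic hypoellipticity.
Haber's paper is our starting point.

\section{Background and statement of results}

Let $X$ be a manifold of dimension $n\geq2$. Throughout, $P\in\Psi^m(X)$ is
classical and properly supported, with complex principal symbol $p$. We
call $q\in T^*X\setminus o$ a \emph{radial point} if $p(q)=0$ and $dp(q)$
is a nonzero complex multiple of $\xi\cdot dx$. A zero of $p$ with
$dp\neq0$ is thus either radial or of principal type.

\begin{define}[{\cite[Definitions 26.4.1 and 26.4.3]{hormander}}]
$P$ is \emph{solvable at} $q$ if, for some $N$ and every
$f\in H^N_\loc(X)$, there is a distribution $u$ with $q\notin\WF(Pu-f)$. It
is \emph{locally solvable at} $x_0\in X$ if $Pu=f$ has a distribution
solution near $x_0$ for all $f$ in a subspace of $C^\infty(X)$ of finite
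codimension.
\end{define}

By \cite[Theorem 26.4.2]{hormander}, local solvability is equivalent to
being able to make $Pu-f$ smooth near $x_0$ for all $f$ in some
$H^N_\loc$. In particular it implies solvability at every point over $x_0$.

Condition $(\Psi)$ holds in an open conic set if there is no nonvanishing
homogeneous $e$ for which $\Im(ep)$ changes sign from $-$ to $+$ along an
oriented null bicharacteristic of $\Re(ep)$ in that set. Condition $(P)$
forbids both sign changes. For a differential operator, $(P)$ holds near
$q$ exactly when $(\Psi)$ holds near both $q$ and $-q$.

\subsection{Previous results on solvability and radial points}

For operators of principal type, Nirenberg and Treves \cite{nt} proved that
$(P)$ implies solvability when $p$ is analytic, and Beals and Fefferman
\cite{bf} removed the analyticity. Dencker \cite{dencker} proved that
$(\Psi)$ is sufficient, and Lerner \cite{lerner} reduced the loss of
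derivatives, relative to the elliptic case, to $3/2$. The necessity of
$(\Psi)$, due to Moyer and H\"ormander \cite[Theorem 26.4.7]{hormander},
does not require principal type. Where $dp$ vanishes, $(\Psi)$ is known not
to be sufficient; see \cite{cpt,denckerlimit}.

The sufficiency proofs treat $P^*$ as an evolution operator on a short time
interval. At a radial point the natural time variable is $\log|\xi|$, and
the interval is infinite. The radial estimates of \cite{melrose,vasy,hv}
handle this when $p$ is real, or when its imaginary part has a fixed
favorable sign. To our knowledge, the sufficiency of $(\Psi)$ or $(P)$ at
radial points has not been treated before.

\subsection{Lagrangian and nonresonant radial points}

Our positive results concern the complex versions of the settings of
\cite{haber} and \cite{gs}. In the first, the radial points fill a conic
Lagrangian submanifold. For real $p$, Haber showed that $P$ is then
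microlocally equivalent to $zD_z+p_0(y)$.

For the second, let $q$ be radial, and multiply $p$ by an elliptic factor
so that it has degree $1$ and $dp(q)$ is real. Then $H_{\Re p}$ descends to
a vector field on the hypersurface $\{\Re p=0\}\subset S^*X$, which
vanishes at the image of $q$. Let $\lambda_1,\dots,\lambda_{2n-2}$ be the
eigenvalues of its linearization there. Since $\Im p$ vanishes to second
order at $q$, another elliptic factor only multiplies them by a common real
number.

\begin{define}
The radial point $q$ is \emph{nonresonant} if $\sum\alpha_j\lambda_j\neq0$
for all nonnegative integers $\alpha_j$, not all zero.
\end{define}

This is a generic condition. It holds at every source or sink, where the
$\Re\lambda_j$ all have the same strict sign. As the eigenvalues come in
conjugate pairs, it implies $\Re\lambda_j\neq0$ for all $j$.

\subsection{Statement of results}

The first two theorems place no condition on the lower-order terms of $P$.

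\begin{thm}\label{thm:lag}
Let $q$ lie on a conic Lagrangian submanifold of radial points of $P$. Then
$P$ is solvable at $q$ if and only if $p$ satisfies $(\Psi)$ near $q$. In
that case there is $s\in\R$ such that, for every $\epsilon>0$ and
$f\in H^{s+\epsilon}_\loc$, there is $u\in H_\loc^{s+m-3/2-\epsilon}$ with
$q\notin\WF(Pu-f)$.
\end{thm}

This applies to Keldysh operators with complex coefficients.

\begin{cor}\label{cor:keldysh}
Let $P$ be a differential operator with smooth coefficients and principal
symbol $z\zeta^2+k(y,z,\eta)$, where $k$ is a complex quadratic form in
$\eta$ with $k(0,0,\eta)\neq0$ for real $\eta\neq0$. Then $P$ is locally
solvable at $0$ if and only if $(P)$ holds over a neighborhood of $0$.
\end{cor}

\begin{thm}\label{thm:nonres}
Let $q$ be a nonresonant radial point of $P$.
\begin{enumerate}
\item If $p$ is real analytic near $q$ and satisfies $(P)$ there, then $P$
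is solvable at $q$.
\item Among the $2$-jets of symbols radial at $q$ there is an open dense
set with the following property. If $p$ is smooth and its $2$-jet lies in
this set, then $P$ is solvable at $q$ if and only if $(\Psi)$ holds near $q$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:counter}
The principal symbol $p$ of \eqref{example} satisfies $(P)$, and $dp\neq0$
on $T^*\R^5\setminus o$. Its only zeros over the origin are the rays
through the radial points $\pm dz$. The operator $P_0$ is locally solvable
at the origin. For $c\neq0$, $P_c$ is not solvable at $dz$, and hence is
not locally solvable at the origin.
\end{thm}

At $dz$, this symbol has the same $3$-jet as $z\zeta^2+|\eta|^2$, and $H_p$
is tangent to the Lagrangian $N^*\{z=0\}$. So in Theorem~\ref{thm:lag} it is
not enough for the Lagrangian to be invariant and to contain a radial point.
We do not know whether $(\Psi)$ suffices for all smooth symbols at radial
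points where every $\Re\lambda_j\neq0$.

Each proof starts by writing $P^*$ as an evolution operator in
$t=\log\zeta$. In the Lagrangian case, a canonical transformation removes
the real part of its generator. A conjugation of variable order then removes
the term corresponding to Haber's $p_0(y)$, which is the only term not
integrable in $t$. Each dyadic block of tangential frequencies now has its
own time variable, in which the infinite interval becomes short, and we
apply Dencker's multiplier block by block. In the nonresonant case we build
a multiplier from a factorization of the imaginary part. In the
counterexample, bicharacteristics spend a time comparable to $\log\zeta$ in
a region where $a$ is very small. The phase which $c\,y_3y_4$ accumulates
there produces approximate solutions of $P_c^*v=0$.

\subsection{Further background}

We work in $\R^n$ and write $\|\cdot\|_s$ for Sobolev norms. We use the Weyl
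calculus and the sharp G\aa rding and Fefferman--Phong inequalities as in
\cite[Chapter 18]{hormander}.

\begin{lem}\label{lem:apriori}
If $P$ is solvable at $q$, there are positive integers $N,N'$, a
neighborhood $Y$ of the base point of $q$, and a pseudodifferential
operator $A$ with $q\notin\WF'(A)$, such that
\begin{equation}\label{apriori}
\|v\|_{-N}\leq C\bigl(\|P^*v\|_{N'}+\|v\|_{-N-1}+\|Av\|_0\bigr),
\qquad v\in C_c^\infty(Y).
\end{equation}
Conversely, suppose \eqref{apriori} holds with $N,N'$ real and $A$ possibly
vector valued. Then for each $f\in H^N_\loc$ there is $u\in H^{-N'}$ with
$\WF(Pu-f)\cap T^*Y\subset\WF'(A)$.
\end{lem}

\begin{proof}
The first part is \cite[Lemma 26.4.5]{hormander}. For the second we may take
$f\in H^N$. The Hahn--Banach theorem gives $f=Pu+f'+A^*k$ in $Y$, with
$\|u\|_{-N'}+\|f'\|_{N+1}+\|k\|_0\leq C\|f\|_N$. For a suitable mollifier
$S$, independent of $f$, we have $\|(1-S)f'\|_N\leq\frac12\|f\|_N$. Repeat
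the step with $(1-S)f'$ in place of $f$, and sum the geometric series.
\end{proof}

Solvability at $q$ therefore implies solvability in a conic neighborhood of
$q$. By \cite[Theorem 26.4.7]{hormander}, $(\Psi)$ then holds near $q$. This
proves the necessity in Theorems~\ref{thm:lag} and~\ref{thm:nonres}.

Now let $q$ be radial. Choose linear coordinates
$(y,z)\in\R^{n-1}\times\R$, with duals $(\eta,\zeta)$, so that
$q=(0,0;0,1)$. Put $\theta=\eta/\zeta$ and $\omega=(y,\theta)$. As $dp(q)$
is a nonzero multiple of $dz$, the Malgrange preparation theorem shows that
$\bar p$ is an elliptic multiple of $\zeta(g(\omega)-z)$, where
$g=g_1+ig_2$ vanishes to second order at $0$. Dividing the lower-order
terms successively by $g-z$, we find an elliptic $E\in\Psi^{1-m}$ such that
the Weyl symbol of $EP^*$ near $q$ is $-z\zeta+\zeta g(\omega)+r$. Here $r$
is classical of order $0$ and independent of $z$.

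Take the Fourier transform of $v$ in $z$, and set
$u(t,y)=(2\pi)^{-1/2}e^{t/2}\hat v(y,e^t)$. Then $EP^*$ becomes
\begin{equation}\label{model}
L=D_t+\Op(e^tg+r),\qquad r=r_0(\omega)+e^{-t}r_1(\omega)+O(e^{-2t}),
\end{equation}
where $\Op(a)=a^w(y,e^{-t}D_y)$. We are free to modify $g$ and $r$ away from
$\omega=0$, and we take them bounded with all derivatives for $t\geq0$. The
variable dual to $t$ is $\tau=-z\zeta$. The Hamilton field of $\tau+e^tg_1$
acts on functions of $\omega$ as
\begin{equation}\label{W}
W=H_{g_1}-\theta\cdot\partial_\theta
 =H_{g_1+y\cdot\theta/2}-\tfrac12\,\omega\cdot\partial_\omega .
\end{equation}
Since we have passed to the adjoint, $(\Psi)$ for $p$ implies that $g_2$
does not change sign from $+$ to $-$ along $W$ near $0$. Condition $(P)$
implies that it does not change sign along $W$ at all. The $\lambda_j$ are
the eigenvalues of the linear part $W_0$ of $W$.

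Let $\mathcal D(\delta,t_0)$ be the space of those $u$ which come from
Schwartz functions $v$ with Fourier transform supported in
$\{|\eta|\leq\delta\zeta,\ \zeta\geq e^{t_0}\}$. Unlabelled norms are $L^2$
norms.

\begin{lem}\label{lem:criterion}
Suppose that, for some $\delta,t_0>0$ and some $\chi(\omega)\in C_c^\infty$
equal to $1$ near $0$,
\[
\|e^{st}u\|\leq C\bigl(\|e^{s't}Lu\|+\|e^{s''t}\Op(1-\chi)u\|\bigr),
\qquad u\in\mathcal D(\delta,t_0).
\]
Then \eqref{apriori} holds with $N=-s$, $N'=s'+1-m$, and $q\notin\WF'(A)$.
\end{lem}

\begin{proof}
Apply the hypothesis to $\chi_1(D)\chi_0(y,z)v$, where the cutoffs localize
to a small conic neighborhood of $q$ and to $\zeta\geq e^{t_0}$. In that
region $e^t$ is an elliptic symbol of order $1$. The commutator of $EP^*$
with the cutoffs, the operator $1-\chi_1\chi_0$, and the operator arising
from $\Op(1-\chi)$ are all microsupported away from $q$. They are included
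in $A$.
\end{proof}

\section{Lagrangian argument}

This section proves the sufficiency in Theorem~\ref{thm:lag}, so we assume
$(\Psi)$ near $q$. The statement is invariant under conjugation by elliptic
Fourier integral operators. By \cite[Theorem 21.2.8]{hormander} we may
therefore take the Lagrangian to be $\{z=0,\ \eta=0\}$. All its points being
radial, $g=O(|\theta|^2)$.

\subsection{Principal symbol argument}

For real $p$, the following lemma is the principal symbol part of
\cite{haber}.

\begin{lem}\label{lem:principal}
After a further conjugation, \eqref{model} holds with $g_1=0$ and
$g_2=O(|\theta|^2)$.
\end{lem}

\begin{proof}
The function $G_s(y,\eta)=s^{-2}g_1(y,s\eta)$ is smooth down to $s=0$. Let
$\Phi_s$ be the flow of $-H_{G_s}$ from time $0$ to time $s$. It fixes
$\{\eta=0\}$ pointwise. With $m_\lambda(y,\eta)=(y,\lambda\eta)$, the
identity $G_{s/\lambda}\circ m_\lambda=\lambda^2G_s$ gives
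$\Phi_{s/\lambda}\circ m_\lambda=m_\lambda\circ\Phi_s$. In particular
$\Phi_s$ is defined whenever $|y|+|s\eta|$ is small. In the variable
$t=-\log s$, this is the Hamilton flow of $e^tg_1(y,e^{-t}\eta)$. Hence
\[
(t,\tau,y,\eta)\mapsto\bigl(t,\ \tau-e^tg_1(y',e^{-t}\eta'),\ y',\eta'\bigr),
\qquad (y',\eta')=\Phi_{e^{-t}}(y,\eta),
\]
is a homogeneous canonical transformation fixing $q$. It pulls
$\tau+e^tg$ back to $\tau+ie^t(g_2\circ\Phi_1)(\omega)$. We quantize it and
repeat the division of the lower-order terms.
\end{proof}

Now $W=-\theta\cdot\partial_\theta$. Multiply $g_2$ by a nonnegative cutoff
supported in a small ball, and put $F=e^tg_2(y,e^{-t}\eta)$. Then, globally,
\begin{equation}\label{psibar}
F(t,y,\eta)>0\ \text{ and }\ t'>t\quad\Longrightarrow\quad F(t',y,\eta)\geq0.
\end{equation}

\subsection{Lower-order terms argument}

Let $\mu=e^t/\jb\eta+\jb\eta/e^t$. We write $S(M)$ for the symbols with
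weight $M$ in the metric $dy^2+\jb\eta^{-2}d\eta^2$, with seminorms bounded
uniformly for $t\geq0$. Powers of $\mu$ are admissible weights, uniformly in
$t$.

Let $c_0=r_0(0)$. Conjugation by $e^{ic_0t}$ removes this constant from $L$
and shifts all Sobolev exponents by a fixed amount, so we assume $c_0=0$.
Let $\rho(y)$ be $r_0(y,0)$ times a fixed cutoff equal to $1$ near $0$. By a
preliminary dilation of $y$, we can make $\rho$ as small as we wish in
$C_c^\infty$. Near $\omega=0$, the symbol $r-\rho$ is $O(|\theta|+e^{-t})$,
and we cut it off there. Since $g_2=O(|\theta|^2)$, we obtain
\[
L=D_t+\rho(y)+iF^w+R_0^w,\qquad F\in S(\jb\eta\mu^{-1}),\quad R_0\in S(\mu^{-1}).
\]

\begin{lem}\label{lem:lower}
Let $0<\epsilon\leq1/4$. If $\rho$ is small enough, there are invertible
operators $J_t$, with the symbols of $J_t^{\pm1}$ in $S(\mu^\epsilon)$,
such that
\[
L_1:=J_tLJ_t^{-1}=D_t+iF^w+R^w,\qquad R\in S(\mu^{-1/2}).
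\]
\end{lem}

\begin{proof}
Let $J$ be the right quantization of $\jb\eta^{-i\rho(y)}$, and $J'$ the
left quantization of $\jb\eta^{i\rho(y)}$. Then $J_t=Je^{it\rho}$ has right
symbol $(e^t/\jb\eta)^{i\rho}$, and $e^{-it\rho}J'$ has left symbol
$(e^t/\jb\eta)^{-i\rho}$. Both lie in $S(\mu^\epsilon)$ if
$|\rho|\leq\epsilon/2$. The symbols of $JJ'-1$ and $J'J-1$ tend to zero in
$S(\jb\eta^{2\epsilon-1})$ as $\rho\to0$. So $JJ'$ and $J'J$ are invertible
on $L^2$, and their inverses have symbols in $S(1)$ by \cite{beals}. Thus
$J_t^{-1}=e^{-it\rho}J'(JJ')^{-1}$ is as claimed.

Because $J$ is independent of $t$, we have $J_t(D_t+\rho)=D_tJ_t$ exactly.
Hence $R^w=(i[J_t,F^w]+J_tR_0^w)J_t^{-1}$, whose symbol is in
$S(\mu^{2\epsilon-1})$.
\end{proof}

\subsection{Dyadic argument}

\begin{prop}\label{prop:dyadic}
Let $F\in S(\jb\eta\mu^{-1/2})$ be real and satisfy \eqref{psibar}, let
$R\in S(\mu^{-1/2})$, and put $L_1=D_t+iF^w+R^w$. There is $\delta\in(0,1)$
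such that
\[
\|e^{-t/4}u\|\leq C\|e^{t/4}L_1u\|
\]
for all $u\in C^\infty(\R;\mathcal S(\R^{n-1}))$ which decay, with all
derivatives, faster than any exponential in $t$, and whose Fourier transform
in $y$ is supported in $\jb\eta\leq\delta e^t$.
\end{prop}

The proof rests on the scalar case of the following estimate of Dencker,
which builds on \cite{dencker,lerner}. For $\lambda\geq1$, put
$\Gamma=\lambda\,dy^2+\lambda^{-1}d\eta^2$ and
$S_\lambda^j=S(\lambda^j,\lambda^{-1}\Gamma)$.

\begin{thm}[{\cite[Proposition 3.6]{denckersystems}}]\label{thm:dencker}
Let $G\in L^\infty(\R_x;S^1_\lambda)$ be real and satisfy \eqref{psibar} in
the variable $x$, and let $G_0\in L^\infty(\R_x;S^0_\lambda)$. There are
$T_0,C_0>0$ such that for $0<T\leq T_0$ there is a symbol $b(x,y,\eta)$ with
\[
\lambda^{-1/2}\bigl(\|u\|^2+\|b^wu\|^2\bigr)
\leq C_0T\,\Im\bigl((D_x+iG^w+G_0^w)u,\ b^wu\bigr)
\]
for all Schwartz functions $u$ supported in $|x|\leq T$. Here
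$b\in S(\lambda^{1/2},\Gamma)$, $\Im b\in S(\lambda^{-1/2},\Gamma)$, and
the $(y,\eta)$-derivatives of $b$ of positive order are bounded with respect
to $\Gamma$. These bounds, $T_0$, and $C_0$ depend only on the seminorms of
$G$ and $G_0$.
\end{thm}

The bounds on the derivatives of $b$ give
$\|[b^w,a^w]\|=O(\lambda^{-1/2})$ for $a\in S^0_\lambda$; see
\cite[Lemma 3.3]{denckersystems}.

\begin{proof}[Proof of Proposition~\ref{prop:dyadic}]
Let $\lambda$ range over $1,2,4,\dots$. Choose real $\psi_\lambda(\eta)$,
supported in $\lambda/2\leq\jb\eta\leq2\lambda$, with
$\sum\psi_\lambda^2=1$. Choose $\tilde\psi_\lambda(\eta)\geq0$, equal to $1$
for $\lambda/4\leq\jb\eta\leq4\lambda$ and supported in
$\lambda/8\leq\jb\eta\leq8\lambda$. We take both families bounded in $S(1)$
and use the same letters for the Fourier multipliers. Put
\[
u_\lambda=\psi_\lambda u,\qquad
L_{(\lambda)}=D_t+\bigl(\tilde\psi_\lambda(iF+R)\bigr)^w .
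\]

For fixed $\lambda$, use the increasing time variable
$x=-(\lambda e^{-t})^{1/2}$. Extended by zero to $x\geq0$, the function
$u_\lambda$ is Schwartz and supported in $|x|\leq T:=(2\delta)^{1/2}$. We
have $dx=\frac12|x|\,dt$, and $\mu^{-1/2}\leq C|x|$ on the support of
$\tilde\psi_\lambda$. Setting the symbols equal to zero for $x\geq0$ and for
$t<0$, we see that $2|x|^{-1}L_{(\lambda)}$ satisfies the hypotheses of
Theorem~\ref{thm:dencker}, uniformly in $\lambda$ and $\delta$. Let
$B_\lambda=b^w$ be its multiplier. Since
$\lambda^{-1/2}dx=\frac12e^{-t/2}dt$,
\begin{equation}\label{block}
\int e^{-t/2}\bigl(\|u_\lambda\|^2+\|B_\lambda u_\lambda\|^2\bigr)dt
\leq2C_0T\int\Im(L_{(\lambda)}u_\lambda,B_\lambda u_\lambda)\,dt .
\end{equation}
Here and in the rest of the proof, norms are taken at fixed $t$.

The symbols $e^{t/2}F$, $e^{t/2}R$, and $\lambda^{1/2}\psi_\lambda$ are
uniformly of orders $3/2$, $1/2$, and $1/2$. Therefore
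\[
L_{(\lambda)}u_\lambda=\psi_\lambda L_1u
+e^{-t/2}\bigl(\lambda^{1/2}c^w+S_\lambda\bigr)u,
\qquad \|S_\lambda\|\leq C\lambda^{-1/2},
\]
where $c=\lambda^{-1/2}e^{t/2}\{F,\psi_\lambda\}$ is bounded in
$S^0_\lambda$ and supported in the support of $\psi_\lambda$. The term with
$c$ is too large for the Cauchy--Schwarz inequality, so we use that $c$ is
real. With $B=(\Re b)^w=B_\lambda+O(\lambda^{-1/2})$,
\[
\psi_\lambda Bc^w-c^wB\psi_\lambda
=[\psi_\lambda,B]c^w+B[\psi_\lambda,c^w]+[B,c^w]\psi_\lambda=O(\lambda^{-1/2}).
\]
Also $c^w(1-\tilde\psi_\lambda)=O(\lambda^{-2})$ and
$u_\lambda=\psi_\lambda\tilde\psi_\lambda u$. It follows that
\[
\lambda^{1/2}|\Im(c^wu,B_\lambda u_\lambda)|
\leq C\bigl(\|\tilde\psi_\lambda u\|^2+\lambda^{-1}\|u\|^2\bigr).
\]
The integrand on the right of \eqref{block} is thus at most
\[
e^{t/2}\|\psi_\lambda L_1u\|^2
+Ce^{-t/2}\bigl(\|B_\lambda u_\lambda\|^2+\|\tilde\psi_\lambda u\|^2
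+\lambda^{-1}\|u\|^2\bigr).
\]
For small $T$ we absorb the $B_\lambda u_\lambda$ term, sum over $\lambda$,
and absorb the last two terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lag}]
Take $L_1$ from Lemma~\ref{lem:lower} and $\delta$ from
Proposition~\ref{prop:dyadic}. Let $\Pi=\chi(\jb{D_y}e^{-t}/\delta)$, where
$\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. For $t_0$
large, any $u\in\mathcal D(\delta/16,t_0)$ has frequencies
$\jb\eta\leq\delta e^t/8$, while $1-\Pi$ is supported in
$\jb\eta\geq\delta e^t/2$. By the calculus, $J_t^{-1}(1-\Pi)J_tu$ and
$[L_1,\Pi]J_tu$ have norm $O(e^{-Nt})\|u(t)\|$ at time $t$, for every $N$.
The operators $\Pi J_t$, and $J_t^{-1}$ on the range of $\Pi$, have norm
$O(e^{\epsilon t})$. Applying the proposition to $\Pi J_tu$ gives
\[
\|e^{-(1/4+\epsilon)t}u\|\leq C\|e^{(1/4+\epsilon)t}Lu\|+C\|e^{-t}u\|.
\]
The last term is absorbed for large $t_0$. Lemmas~\ref{lem:criterion}
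and~\ref{lem:apriori} now give the theorem, with $s=\frac14+\Im c_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:keldysh}]
The Lagrangian $N^*\{z=0\}\setminus o$ consists of radial points, and $P$ is
elliptic over $0$ except on the rays through $\pm dz$. By
Theorem~\ref{thm:lag}, $(P)$ holds over a neighborhood of $0$ exactly when
$P$ is solvable at both rays. Given microlocal solutions there, cut each off
to a cone about its ray, add them, and remove the remaining error with an
elliptic parametrix. This makes $Pu-f$ smooth near $0$.
\end{proof}

\section{Nonresonant argument}

Both parts of Theorem~\ref{thm:nonres} follow from the next proposition.
Factoring the imaginary part is the idea of \cite{nt}. In the principal type
setting, the factor $b$ is used as a multiplier in
\cite{dencker96,lerner98}.

\begin{prop}\label{prop:factor}
Let $q$ be nonresonant. Suppose that near $\omega=0$ there are smooth real
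functions $a,b,\kappa$ with $g_2=ab$, $a\geq0$, and $Wb\geq\kappa b$. Then
$P$ is solvable at $q$.
\end{prop}

We need a classical fact; compare \cite[Section 4]{gs}.

\begin{lem}\label{lem:cohom}
If $q$ is nonresonant and $k$ is smooth with $k(0)=0$, then $W\phi=k$ has a
smooth solution near $0$.
\end{lem}

\begin{proof}
By nonresonance, $W_0$ is invertible on homogeneous polynomials of each
positive degree. Borel's lemma thus reduces us to $k$ flat at $0$. Localize,
making $W$ linear outside a small ball. Write $k=k_++k_-$, with $k_\pm$
supported near $0$, $k_+$ flat on the unstable manifold, and $k_-$ flat on
the stable manifold. Take
\[
\phi=-\int_0^\infty k_+\circ e^{sW}\,ds+\int_{-\infty}^0k_-\circ e^{sW}\,ds .
\]
The distance to the relevant manifold decays exponentially, while
derivatives of the flow grow at most exponentially. So both integrals
converge in $C^\infty$.
\end{proof}

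\begin{proof}[Proof of Proposition~\ref{prop:factor}]
If $b(0)\neq0$, we replace $(a,b,\kappa)$ by $(a|b|,\sgn b,0)$. Choose
$s\in\R$ so that $\nu=2s+2\Im r_0$ satisfies $\nu(0)=-1-\kappa(0)$. Solve
$W\phi=-(\kappa+\nu+1)$, and replace $(a,b)$ by $(e^{-\phi}a,e^\phi b)$. Then
\[
\sigma':=(W+\nu+1)b\geq0\quad\text{near }0.
\]
Extend $a\geq0$ and $b$ with compact support, and take $g_2=ab$ everywhere.
Put
\[
h=e^{-t},\qquad A=\Op(a),\qquad B=h^{-1}\Op(b),\qquad \rho=\rho_0(\omega)-h^{1/2},
\]
where the real function $\rho_0\in C_c^\infty$ will be chosen below. Our
multiplier is $M=e^{2st}(B+\Op\rho)$.

We compute $2\Im(Lu,Mu)$ as a quadratic form in $e^{st}u$, modulo operators
of norm $O(h)$. The terms $D_t+\Op(h^{-1}g_1+r)$ contribute
\[
h^{-1}\Op(\sigma')+\Op\bigl((\partial_t+W+\nu)\rho+\{\Re r_0,b\}+2b\Im r_1\bigr).
\]
For the remaining term, write
$h^{-1}\Op(ab)=\frac12(AB+BA)+h\Op(c)+O(h^3)$, with $c$ real. Since
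$[B,[B,A]]=-\Op(H_b^2a)+O(h^2)$, the contribution of $ih^{-1}\Op(ab)$ is
\[
2(B+\tfrac12\Op\rho)A(B+\tfrac12\Op\rho)
+\Op\bigl(2cb-\tfrac12H_b^2a-\tfrac12a\rho^2\bigr).
\]
The Fefferman--Phong inequality gives $A\geq-C_1h^2$, so the first term is
at least $-2C_1\Op(b^2)+O(h)$. Altogether the form is bounded below by
$h^{-1}\Op(\sigma')+\Op(\sigma)-Ch$, where
\begin{gather*}
\sigma=\sigma_0+h^{1/2}(\tfrac12-\nu+a\rho_0),\qquad
\sigma_0=(W+\nu)\rho_0-\tfrac12a\rho_0^2+e,\\
e=\{\Re r_0,b\}+2b\Im r_1+2cb-\tfrac12H_b^2a-2C_1b^2 .
\end{gather*}
The function $e$ does not depend on $\rho_0$, and $e(0)=0$ if $b$ vanishes
to second order. We claim that $\rho_0$ can be chosen so that
$\sigma\geq h^{1/2}/4$ in a fixed neighborhood of $0$, for small $h$.

Suppose first that $\nu(0)\neq0$. It suffices to make $\sigma_0(0)>0$, and
we take $\rho_0$ constant near $0$, with the sign of $\nu(0)$. If $a(0)=0$,
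a large constant works. If $a(0)>0$, then $b=g_2/a$ vanishes to second
order, so $e(0)=0$ and a small constant works.

Suppose next that $\nu(0)=0$. Then $\kappa(0)=-1$, so $b(0)=0$ by our first
normalization. The nonnegative function $\sigma'$ vanishes at $0$, hence so
does its differential $db(0)\circ(W_0+1)$. By \eqref{W}, $W_0+\frac12$ is a
Hamiltonian matrix, so the spectrum of $W_0$ is invariant under
$\lambda\mapsto-1-\lambda$. As $0$ is not an eigenvalue, neither is $-1$.
Thus $db(0)=0$ and $e(0)=0$. Choose a linear form $\ell$ with
$W_0\ell=-de(0)$. Since $W_0$ is hyperbolic, there is a quadratic form $Q$
with $W_0Q\geq|\omega|^2$. For $\rho_0=\ell+KQ$ near $0$,
\[
\sigma_0\geq(K-C)|\omega|^2-C_K|\omega|^3,
\]
with $C$ independent of $K$. Taking $K>C$ gives $\sigma_0\geq0$ near $0$.
As $\nu$ and $\rho_0$ vanish at $0$, the claim follows.

Let $\chi$ equal $1$ near $0$ and be supported in an open set where both
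inequalities hold. For large $C$, the symbols $\sigma'+C(1-\chi)^2$ and
$\sigma-h^{1/2}/4+C(1-\chi)^2$ are nonnegative everywhere. Apply the
Fefferman--Phong inequality to the first and the sharp G\aa rding inequality
to the second. For $t_0$ large and $u\in\mathcal D(1,t_0)$, we get
\[
\tfrac18\|e^{(s-1/4)t}u\|^2\leq2\Im(Lu,Mu)+C\|e^{(s+1/2)t}\Op(1-\chi)u\|^2 .
\]
Finally $|(Lu,Mu)|\leq C\|e^{(s+5/4)t}Lu\|\,\|e^{(s-1/4)t}u\|$, so
Lemmas~\ref{lem:criterion} and~\ref{lem:apriori} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonres}]
(1) By Weierstrass preparation we can take $g$ analytic. If $g_2\equiv0$,
take $a=b=\kappa=0$. Otherwise factor $g_2$ into irreducible real analytic
germs. Let $b$ be the product of the distinct factors which occur to an odd
power and take both signs in every neighborhood of $0$. After changing the
sign of $b$ if necessary, $a=g_2/b\geq0$ near $0$.

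Let $k$ be one of the factors of $b$, and let $k'$ be the product of the
other distinct factors of $g_2$. At a point where $k=0$ and $k'Wk\neq0$, the
function $g_2$ would change sign along $W$, contrary to $(P)$. So $k'Wk$
vanishes on $k^{-1}(0)$. By the real Nullstellensatz \cite{risler}, an
irreducible germ which changes sign divides every analytic germ vanishing on
its zero set. Hence $k$ divides $Wk$. It follows that $Wb=\kappa b$ with
$\kappa$ analytic, and Proposition~\ref{prop:factor} applies.

(2) Let $\gamma_1+i\gamma_2$ be the quadratic part of $g$. The map sending
the $2$-jet of $p$ to this form is continuous and open. Consider the two
open conditions:
\begin{itemize}
\item $W_0\gamma_2>0$ at every nonzero point of $\gamma_2^{-1}(0)$;
\item $W_0\gamma_2<0$ at some point of $\gamma_2^{-1}(0)$.
\end{itemize}
Their union is dense. Indeed, if both fail, then $\gamma_2$ and
$W_0\gamma_2$ vanish at some $\omega_0\neq0$. Perturb $\gamma_1$ so that
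$W_0\omega_0$ is not parallel to $\omega_0$, keeping
$W_0\gamma_2(\omega_0)\leq0$. Then add to $\gamma_2$ a small form which
vanishes at $\omega_0$ and has negative derivative there in the direction
$W_0\omega_0$.

Under the first condition, Finsler's lemma \cite{finsler} gives
$\kappa\in\R$ such that $W_0\gamma_2-\kappa\gamma_2$ is positive definite.
Then Proposition~\ref{prop:factor} applies with $a=1$ and $b=g_2$, so $P$ is
solvable and $(\Psi)$ holds. Under the second, $\gamma_2$ changes sign from
$+$ to $-$ along $W_0$. By scaling, $g_2$ does so along $W$ arbitrarily near
$0$. Then $(\Psi)$ fails and $P$ is not solvable.
\end{proof}

\section{Nonsolvability argument}

It remains to prove Theorem~\ref{thm:counter}. We have
\begin{gather*}
p=z\zeta^2+|\eta|^2-\beta\eta_1\zeta-ia\eta_3\zeta,\\
P_c^*=D_zzD_z+|D_y|^2+(c\,y_3y_4-V+iaD_3)D_z .
\end{gather*}
Here $\partial_z\Re p=\zeta^2$, and $\partial_\eta\Re p=2\eta$ when
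$\zeta=0$, so $d\Re p$ never vanishes. Over the origin $p=|\eta|^2$, and
$dp=\zeta^2dz$ at its zeros. Along $H_{\Re p}$, the variable $\eta_3$ is
constant and $\dot\zeta=-\zeta^2$, so $\zeta$ keeps its sign. As $a\geq0$,
$\Im p$ does not change sign. Because $d\Re p\neq0$, this is enough to
verify $(P)$, by \cite[Lemma 26.4.10 and Theorem 26.4.12]{hormander}.

\subsection{The case $c=0$}

Let $v\in C_c^\infty$ be supported in the unit ball, and let $u$ be its
unitary Fourier transform in $z$. Then $P_0^*$ becomes $S+ia\zeta D_3$,
where $S=-\zeta D_\zeta\zeta+|D_y|^2-\zeta V$. The operator $S$ commutes with
$D_3$. It is symmetric on each half-space $\pm\zeta>0$, since the boundary
terms carry a factor $\zeta^2$. Pairing with $(\sgn\zeta)D_3u$ and taking
imaginary parts gives
\[
I:=\int a|\zeta|\,|D_3u|^2\leq\|D_3P_0^*v\|\,\|v\|.
\]
Pairing instead with $(\sgn\zeta)(1+|\zeta|)^{-1}u$ gives
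\[
\frac12\int\frac{\zeta^2|u|^2}{(1+|\zeta|)^2}\leq\|P_0^*v\|\,\|v\|+CI^{1/2}\|v\|.
\]
The left side dominates a multiple of $\|v\|^2$, because $v$ is supported in
$|z|\leq1$. Hence $\|v\|\leq C\|P_0^*v\|_1$, and $P_0u=f$ is solvable in the
unit ball for every $f\in L^2$.

\subsection{The phase function}

Let $c\neq0$. If the Fourier transform of $v$ in $z$ is
$\zeta^{-1}U(\log\zeta,y)$, supported in $\zeta>0$, then that of $-iP_c^*v$
is $\mathcal LU$, where
\[
\mathcal L=\partial_t+\beta\partial_1-ia\partial_3+y_1y_2-ic\,y_3y_4+ie^{-t}\Delta_y .
\]
In the region $y_2>0$, $|y_3|<|y_4|$, we use the coordinates $y_2,y_4$ and
\[
s=\frac{y_1}{y_2},\qquad
\sigma=\int_0^{y_3}\frac{dx}{(y_4^2-x^2)^2},\qquad
t'=t-y_2^{-2}\arctan s .
\]
Both $s$ and $\sigma$ range over $\R$. A direct computation gives
\begin{equation}\label{leaf}
\partial_t+\beta\partial_1-ia\partial_3=y_2^2\,\mathcal Y,\qquad
\mathcal Y=(1+s^2)\partial_s-is^2\partial_\sigma .
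\end{equation}

Put $Z=\sigma+i(s-\arctan s)$ and $dm=(1+s^2)^{-1}d\sigma\,ds$, and define
\[
Kk(s,\sigma)=\frac i{2\pi}\iint\frac{k(s',\sigma')}{Z-Z'}\,dm',
\]
integrating in $\sigma'$ first. After a Fourier transform in $\sigma$, with
dual variable $\varsigma$, the kernel is
$\sgn(\varsigma)e^{-\varsigma\Im(Z-Z')}$ where $\varsigma(s-s')>0$, and zero
elsewhere. It is bounded by $1$. From this form we read off that
$K:C_c^\infty(\R^2)\to C^\infty(\R^2)$ is continuous and that
$\mathcal YK=1$.

Let $\Omega_R=[-R,R]^2$. Fix a smooth $0\leq\chi\leq1$, equal to $1$ on
$\Omega_1$ and supported in $\Omega_2$, and put
$\chi_R=\chi(s/R,\sigma/R)$. Regard $\kappa=c\,y_3y_4$ as a function of
$(\sigma,y_4)$, and set
\[
\varphi(s,\sigma,y_4)=K(i\chi_R\kappa).
\]
Then $\mathcal Y\varphi=i\kappa$ on $\Omega_R$. The next lemma shows that
$\Re\varphi$ has an arbitrarily high interior peak.

\begin{lem}\label{lem:peak}
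Fix $y_4=b$ with $cb>0$. There are $c_1,C_1>0$, independent of $R$, such
that for large $R$
\[
\Re\varphi(0,0,b)\geq c_1\log R-C_1,\qquad
\Re\varphi(s,\sigma,b)\leq C_1\ \text{ on }\ \Omega_R\setminus\Omega_{R/2}.
\]
\end{lem}

\begin{proof}
The function $\kappa$ is bounded, and
$0<\partial_\sigma\kappa=cb(b^2-y_3^2)^2\leq C\jb\sigma^{-2}$. Integration
by parts in $\sigma'$ gives
\[
2\pi\Re\varphi=\iint\log\frac R{|Z-Z'|}\ \partial_{\sigma'}(\chi_R\kappa)\,dm' .
\]
For $(s,\sigma)\in\Omega_R$, we have $|\sigma-\sigma'|\leq|Z-Z'|\leq6R$ on
the support of the integrand. As $\partial_\sigma\chi_R=O(1/R)$, the term
in which $\chi_R$ is differentiated is $O(1)$. What remains is the integral
of the logarithm against the positive measure
$\chi_R\,\partial_\sigma\kappa\,dm$. This measure has bounded total mass,
and a fixed positive mass on $\Omega_1$. The lower bound at $Z=0$ follows.

Outside $\Omega_{R/2}$ we have $|Z|\geq R/3$, so the logarithm is at most
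$\log12$ for $(s',\sigma')\in\Omega_{R/8}$. Elsewhere we bound it by
$\log^+(R/|\sigma-\sigma'|)$. The region $|\sigma'|>R/8$ then contributes at
most $C/R$, and the region $|s'|>R/8$ at most $CR^{-1}\log R$.
\end{proof}

\subsection{Approximate solutions}

We finish by H\"ormander's method of contradicting the a priori estimate.

\begin{proof}[End of the proof of Theorem~\ref{thm:counter}]
Suppose that $P_c$ is solvable at $dz$, so that \eqref{apriori} holds.
Choose $b$, with $cb>0$, so small that the cone
\[
\mathcal C=\{|(y,z)|\leq4|b|,\ |\eta|\leq|b|\zeta\}
\]
lies over $Y$ and misses $\WF'(A)$. Put $J=5N+5N'+10$. By
Lemma~\ref{lem:peak} we can fix $R$ so that
\[
M:=\max_{\Omega_R}\Re\varphi(\cdot,\cdot,b)\geq C_1+J.
\]
This maximum is attained in $\Omega_{R/2}$.

Now let $T\to\infty$, and work in the box
\[
(s,\sigma)\in\Omega_{2R},\quad|t'-3T|\leq1,\quad
|y_2-T^{-1/2}|\leq T^{-3/2},\quad|y_4-b|\leq T^{-1}.
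\]
For large $T$, we have there
\[
T\leq t\leq5T,\qquad|y|\leq2|b|,\qquad y_2^{-2}\varphi=T\varphi(s,\sigma,b)+O(1).
\]
Call a family of functions on the box \emph{tame} if each of its derivatives
is bounded by a power of $T$. This means the same in the old and the new
coordinates. The function $e^{T-t}$ is tame.

Let $E=\jb s^{-1}\exp(y_2^{-2}\varphi)$. The factor $\jb s^{-1}$ cancels the
term $y_1y_2=y_2^2s$ of $\mathcal L$. By \eqref{leaf},
\[
E^{-1}\mathcal LE=y_2^2(\mathcal Y+e^{-T}H)\quad\text{on }\Omega_R,
\qquad H=iy_2^{-2}e^{T-t}E^{-1}\Delta_yE,
\]
and the differential operator $H$ has tame coefficients. Let
$\alpha_0(t',y_2,y_4)$ be a tame cutoff supported in the three intervals
above and equal to $1$ at their center. Define
\[
\alpha_{j+1}=-K(\chi_RH\alpha_j),\qquad \alpha=\sum_{j<J}e^{-jT}\alpha_j .
\]
Since $K$ acts only in $(s,\sigma)$, each $\alpha_j$ is tame and supported
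in the same three intervals. On $\Omega_R$ we have
$(\mathcal Y+e^{-T}H)\alpha=e^{-JT}H\alpha_{J-1}$. Set
\[
U=e^{-MT}\chi_{R/2}\,E\,\alpha .
\]
Then $U$ is compactly supported and tame, and $\sup|U|$ is bounded below. On
the support of $d\chi_{R/2}$ we have $e^{-MT}|E|\leq Ce^{-JT}$. Hence
$e^{JT}\mathcal LU$ is tame.

Let $v$ be the Schwartz function corresponding to $U$. Its frequencies
satisfy $e^T\leq\zeta\leq e^{5T}$. By tameness, $\|U\|$ is bounded below by a
negative power of $T$. So for large $T$ we have $\|v\|_0^2\geq e^{-6T}$ and
$\|v\|_N\leq e^{5NT}$. Using $\|v\|_0^2\leq\|v\|_N\|v\|_{-N}$, we find
\begin{equation}\label{sizes}
\begin{gathered}
\|v\|_{-N}\geq e^{-(5N+6)T},\qquad\|v\|_{-N-1}\leq e^{-T}\|v\|_{-N},\\
\|P_c^*v\|_{N'}\leq e^{(5N'+3-J)T}\leq e^{-T}\|v\|_{-N}.
\end{gathered}
\end{equation}

Finally, each application of $z$ or of $D_j/D_z$ to $v$ gains a factor
$e^{-T}$ and loses only a power of $T$. Choose cutoffs $\chi_0(y,z)$ and
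$\chi_1(\eta,\zeta)$ whose product is supported in $\mathcal C$, with
$\chi_0=1$ for $|(y,z)|\leq3|b|$, and $\chi_1=1$ for
$|\eta|\leq|b|\zeta/2$, $\zeta\geq1$. Then $(1-\chi_0)v$ and
$(1-\chi_1(D))v$ are $O(e^{-kT})$ in every Sobolev norm, for every $k$. The
operator $A\chi_0\chi_1(D)$ is smoothing. Applying \eqref{apriori} to
$\chi_0v$ and using \eqref{sizes}, we obtain
$\|v\|_{-N}\leq Ce^{-T}\|v\|_{-N}$. This is false for large $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{beals} R. Beals, \emph{Characterization of pseudodifferential
operators and applications}, Duke Math. J. 44 (1977), 45--57.

\bibitem{bf} R. Beals and C. Fefferman, \emph{On local solvability of linear
partial differential equations}, Ann. of Math. 97 (1973), 482--498.

\bibitem{cpt} F. Colombini, L. Pernazza, and F. Treves, \emph{Solvability
and nonsolvability of second-order evolution equations}, in Hyperbolic
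Problems and Related Topics, International Press, 2003, 111--120.

\bibitem{dencker96} N. Dencker, \emph{The solvability of non $L^2$ solvable
operators}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1996), 1--11.

\bibitem{dencker} N. Dencker, \emph{The resolution of the Nirenberg--Treves
conjecture}, Ann. of Math. 163 (2006), 405--444.

\bibitem{denckersystems} N. Dencker, \emph{On the solvability of systems of
pseudodifferential operators}, in Geometric Aspects of Analysis and
Mechanics, Progr. Math. 292, Birkh\"auser, 2011, 121--159. Numbering as in
arXiv:0801.4043.

\bibitem{denckerlimit} N. Dencker, \emph{Solvability and complex limit
bicharacteristics}, in Analysis as a Tool in Mathematical Physics,
Birkh\"auser, 2020; arXiv:1612.08680.

\bibitem{finsler} P. Finsler, \emph{\"Uber das Vorkommen definiter und
semidefiniter Formen in Scharen quadratischer Formen}, Comment. Math. Helv.
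9 (1936), 188--192.

\bibitem{gz} J. Galkowski and M. Zworski, \emph{Analytic hypoellipticity of
Keldysh operators}, Proc. Lond. Math. Soc. 123 (2021), 498--516.

\bibitem{gs} V. Guillemin and D. Schaeffer, \emph{On a certain class of
Fuchsian partial differential equations}, Duke Math. J. 44 (1977), 157--199.

\bibitem{haber} N. Haber, \emph{A normal form around a Lagrangian
submanifold of radial points}, Int. Math. Res. Not. (2014); arXiv:1210.1275.

\bibitem{hv} N. Haber and A. Vasy, \emph{Propagation of singularities around
a Lagrangian submanifold of radial points}, Bull. Soc. Math. France 143
(2015), 679--726.

\bibitem{hmv} A. Hassell, R. Melrose, and A. Vasy, \emph{Microlocal
propagation near radial points and scattering for symbolic potentials of
order zero}, Anal. PDE 1 (2008), 127--196.

\bibitem{hormander} L. H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators III, IV}, Springer, 1985.

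\bibitem{lerner98} N. Lerner, \emph{Perturbation and energy estimates}, Ann.
Sci. \'Ecole Norm. Sup. 31 (1998), 843--886.

\bibitem{lerner} N. Lerner, \emph{Cutting the loss of derivatives for
solvability under condition $(\Psi)$}, Bull. Soc. Math. France 134 (2006),
559--631.

\bibitem{melrose} R. Melrose, \emph{Spectral and scattering theory for the
Laplacian on asymptotically Euclidian spaces}, in Spectral and Scattering
Theory, Dekker, 1994, 85--130.

\bibitem{nt} L. Nirenberg and F. Treves, \emph{On local solvability of
linear partial differential equations I, II}, Comm. Pure Appl. Math. 23
(1970), 1--38 and 459--509.

\bibitem{risler} J.-J. Risler, \emph{Le th\'eor\`eme des z\'eros en
g\'eom\'etries alg\'ebrique et analytique r\'eelles}, Bull. Soc. Math.
France 104 (1976), 113--127.

\bibitem{vasy} A. Vasy, \emph{Microlocal analysis of asymptotically
hyperbolic and Kerr--de Sitter spaces (with an appendix by S. Dyatlov)},
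Invent. Math. 194 (2013), 381--513.

\end{thebibliography}

\end{document}
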